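\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\bi}{\mathbf i}
\newcommand{\one}{\mathbf 1}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1}}

\begin{document}

\title[Decompositions of regular Dirac hypergraphs]{Decompositions of regular Dirac hypergraphs into perfect matchings}
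\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $k\ge3$ there is a constant $C$ such that, for large $n\in k\N$, every $D$-regular $k$-uniform hypergraph on $n$ vertices with $D\ge\frac12\binom{n-1}{k-1}+Cn^{k-2}$ decomposes into perfect matchings. This is a hypergraph analogue of the $1$-factorization conjecture, and the bound is best possible up to the $O(n^{k-2})$ term. It implies the Dirac-type version of Baranyai's theorem conjectured by Glock, K\"uhn, and Osthus, with minimum codegree $n/2+O(1)$ in place of $(1/2+\eps)n$. We also determine the chromatic index of regular hypergraphs of density above $1/2$ when $k\nmid n$. Both results come from a decomposition theorem which applies at every constant density.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{$k$-graph} $H$ consists of a vertex set and a family of $k$-element subsets of it, called \emph{edges}. We identify $H$ with this family. A \emph{matching} is a set of pairwise disjoint edges, and it is \emph{perfect} if it covers every vertex. We say that $H$ is \emph{$D$-regular} if each vertex lies in exactly $D$ edges. The \emph{minimum codegree} $\delta_{k-1}(H)$ is the least number of edges containing a set of $k-1$ vertices. The \emph{chromatic index} of $H$ is the least number of matchings into which $H$ can be partitioned, and a \emph{$1$-factorization} is a partition of $H$ into perfect matchings.

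A $k$-graph with a $1$-factorization is regular, and its order is divisible by $k$. We determine, up to a lower order term, the degree from which these two conditions are sufficient.

\subsection{Perfect matchings in Dirac hypergraphs}

R\"odl, Ruci\'nski, and Szemer\'edi~\cite{RRS} found the least codegree that forces a perfect matching in a $k$-graph of large order $n\in k\N$. It equals $n/2-O(1)$, and the obstruction is parity. For an $n$-set $V$, a subset $A\subseteq V$, and $i\in\{0,1\}$, let
\[
\cP(A,i):=\{e\subseteq V: |e|=k,\ |e\cap A|\equiv i \pmod 2\}.
\]
This $k$-graph has no perfect matching if $|A|\not\equiv in/k\pmod2$. Under a condition on vertex degrees there is a second obstruction, namely a set of fewer than $n/k$ vertices meeting all edges. It allows minimum degree about $(1-(1-1/k)^{k-1})\binom{n-1}{k-1}$, but it cannot occur in a regular $k$-graph. See~\cite{MS} for an account of recent progress on these thresholds.

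Kang, Kelly, K\"uhn, Osthus, and Pfenninger~\cite{KKKOP} showed that a $k$-graph at the codegree threshold has far more than one perfect matching. It carries an optimally spread distribution on perfect matchings, and so it still has one after its edges are sampled with probability $Cn^{1-k}\log n$. Another measure of abundance is the number of \emph{edge-disjoint} perfect matchings. The most one can hope for in that direction is a $1$-factorization.

\subsection{Decompositions into perfect matchings}

For graphs, the $1$-factorization conjecture (see Chetwynd and Hilton~\cite{CH}) asserts that a $D$-regular graph of even order $n$ has a $1$-factorization if $D\ge2\lceil n/4\rceil-1$. Perkovi\'c and Reed~\cite{PR} proved it asymptotically, and Csaba, K\"uhn, Lo, Osthus, and Treglown~\cite{CKLOT} proved it for all large $n$.

For $k\ge3$, Baranyai~\cite{Bar} determined the chromatic index of the complete $k$-graph. In particular, it has a $1$-factorization when $k\mid n$. Keevash~\cite{Kee} extended the latter statement to large regular $k$-graphs satisfying a strong quasirandomness condition. Recently, Chaterjee, Ferber, Sales, and Shurman~\cite{CFSS} showed that almost all $3$-graphs have chromatic index equal to their maximum degree. Glock, K\"uhn, and Osthus proposed a Dirac-type version of Baranyai's theorem.

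\begin{conjecture}[\cite{GKO}]\label{conj}
For all $k$ and $\eps>0$ and all large $n\in k\N$, every regular $n$-vertex $k$-graph $H$ with $\delta_{k-1}(H)\ge(1/2+\eps)n$ has a $1$-factorization.
\end{conjecture}

To our knowledge, only approximate versions were known for $k\geq3$. Following work of Frieze and Krivelevich~\cite{FK} on pseudorandom hypergraphs, Ferber, Krivelevich, and Sudakov~\cite{FKS} and Joos, K\"uhn, and Sch\"ulke~\cite{JKS} obtained packings of spanning structures under codegree conditions. The last of these results shows that the $k$-graphs in Conjecture~\ref{conj} have edge-disjoint perfect matchings covering all but $o(n^k)$ edges.

\subsection{A Dirac-type version of Baranyai's theorem}

Our main result needs no assumption on codegrees.

\begin{theorem}\label{thm:main}
For every $k\ge3$ there are $C$ and $n_0$ such that the following holds for all $n\in k\N$ with $n\ge n_0$. Every $D$-regular $n$-vertex $k$-graph with
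\[
D\ge\frac12\binom{n-1}{k-1}+Cn^{k-2}
\]
has a $1$-factorization.
\end{theorem}

All vertex degrees of $H$ are at least $\binom{n-1}{k-1}\delta_{k-1}(H)/(n-k+1)$. Hence Theorem~\ref{thm:main} gives Conjecture~\ref{conj} for $k\ge3$ in a stronger form. (The case $k=2$ is in~\cite{PR}.)

\begin{corollary}
For every $k\ge3$ there is $C$ such that, for large $n\in k\N$, every regular $n$-vertex $k$-graph $H$ with $\delta_{k-1}(H)\ge n/2+C$ has a $1$-factorization.
\end{corollary}

Thus a regular $k$-graph splits completely into perfect matchings once its codegree exceeds the threshold of~\cite{RRS} by a constant. We do not determine the best value of $C$ in either statement.

\begin{remark}
For infinitely many $n\in k\N$ there is a regular $k$-graph of degree $\frac12\binom{n-1}{k-1}-O(n^{k-2})$ with no perfect matching. Let $|A|=n/2$, so that all degrees in $\cP(A,i)$ are $\frac12\binom{n-1}{k-1}+O(n^{k-2})$. If $k$ is even, take $n/k$ odd and $i\not\equiv n/2\pmod 2$. Then $\cP(A,i)$ is vertex-transitive and has no perfect matching. If $k$ is odd, let $n/2$ be an odd multiple of $k$ and let $i=0$. Let $\Z_{n/2}$ rotate $A$ and $V\setminus A$ simultaneously. Deleting a full orbit of edges with $|e\cap A|=0$, or one with $|e\cap A|=k-1$, changes the difference between the two vertex degrees by $k$, or by $2-k$. These numbers are coprime, so deleting $O(n^{k-2})$ orbits makes $\cP(A,0)$ regular.
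\end{remark}

We also obtain the analogue of Baranyai's theorem without divisibility, and a dense hypergraph analogue of K\H onig's edge-colouring theorem.

\begin{theorem}\label{thm:index}
Let $k\ge3$ and $\eps>0$, and let $n$ be sufficiently large.
\begin{enumerate}[label=\upshape(\roman*)]
\item Every $D$-regular $n$-vertex $k$-graph $H$ with $D\ge(1/2+\eps)\binom{n-1}{k-1}$ has chromatic index $\lceil|H|/\lfloor n/k\rfloor\rceil$.
\item Every $D$-regular $k$-partite $k$-graph with classes of size $n$ and $D\ge(1/2+\eps)n^{k-1}$ has a $1$-factorization.
\end{enumerate}
\end{theorem}

\subsection{Linked hypergraphs}

These results follow from theorems which hold at any constant density. Let $H$ be a $k$-graph on an $n$-set $V$ with a partition into \emph{parts} $V_1,\dots,V_s$. For $X\subseteq V$ put $\bi(X):=(|X\cap V_1|,\dots,|X\cap V_s|)$. The vectors $\bi(e)$ with $e\in H$ are the \emph{types} of $H$. They generate a lattice $\Lambda$, and we call $X$ \emph{admissible} if $\bi(X)\in\Lambda$. The vertex set of any matching is admissible.

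Write $S+v$ for $S\cup\{v\}$. A \emph{$t$-walk} from $u$ to $v$ is a sequence $u=u_0,S_1,u_1,\dots,S_t,u_t=v$ in which all the $u_j$ lie in one part, each $S_j$ is a $(k-1)$-set, and $S_j+u_{j-1}$ and $S_j+u_j$ are edges.

\begin{definition}[Linkedness]
Let $t\ge2$ and $\eta>0$. We say that $H$ is \emph{$(\eta,t)$-linked} if there are at least $\eta n^k$ edges of each type, and any two (possibly equal) vertices of the same part are joined by at least $\eta n^{kt-1}$ $t$-walks.
\end{definition}

When we call a subhypergraph of $H$ linked, we use the induced partition and require in addition that it has the same types as $H$.

\begin{theorem}\label{thm:linked}
Let $1/n\ll\eta,1/t,1/k$ with $k\ge3$. Let $H$ be a regular $(\eta,t)$-linked $k$-graph on an $n$-set $V$. Then $H$ has a $1$-factorization if and only if $V$ is admissible.
\end{theorem}

In the next theorem each matching is required to miss a prescribed set.

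\begin{theorem}\label{thm:missing}
Let $1/n\ll\beta\ll\eta,1/t,1/k,1/w$ with $k\ge3$. Let $H$ be an $(\eta,t)$-linked $k$-graph on an $n$-set $V$. Let $W_1,\dots,W_D\subseteq V$ have size at most $w$ and admissible complements. Suppose that each vertex $v$ lies in exactly $D-d_H(v)$ of these sets, and that $D-d_H(v)\le\beta n^{k-1}$. Then $H$ can be partitioned into matchings $M_1,\dots,M_D$ with $V(M_c)=V\setminus W_c$ for all $c$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:index}]
In (ii), take the $k$ classes as parts. For any two vertices $u,v$ of one class there are at least $2\eps n^{k-1}$ sets $S$ with $S+u,S+v\in H$. So $H$ is $(\eta,2)$-linked for some $\eta=\eta(k,\eps)$, and Theorem~\ref{thm:linked} applies.

In (i), $H$ is linked for the same reason, with a single part and $\Lambda=k\Z$. Let $q:=\lfloor n/k\rfloor$ and $m:=\lceil|H|/q\rceil$. Clearly $m$ matchings are needed. We have $0\le mq-|H|<q\le m$ and
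\[
(m-D)n=m(n-kq)+k(mq-|H|).
\]
Order $V$ cyclically and lay down $m$ consecutive intervals, of which $mq-|H|$ have length $n-kq+k$ and the others have length $n-kq$. Each vertex lies in exactly $m-D=O(n^{k-2})$ of them. Now apply Theorem~\ref{thm:missing}.
\end{proof}

\subsection{Notation}

Throughout, $k\ge3$ and $t\ge 2$. The \emph{link} of a vertex $v$ is $N_H(v):=\{S:|S|=k-1,\ S+v\in H\}$, and $d_H(v):=|N_H(v)|$. An $n$-vertex $k$-graph is \emph{$(D,\beta)$-regular} if all but at most $\beta n$ vertices have degree $D\pm\beta n^{k-1}$. For a function $\omega$ on edges we put $\omega(G):=\sum_{e\in G}\omega(e)$. Constants in a hierarchy such as $a\ll b,c$ are chosen from right to left. Unless we say otherwise, constants implicit in $O(\cdot)$ and $\Omega(\cdot)$ may depend on $k,t,\eta,w$, but not on the smaller constants of a hierarchy. An event holds \emph{with high probability} if it fails with probability at most $\exp(-n^{\Omega(1)})$.

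\subsection{Proof outline}

We first show that an almost regular linked $k$-graph has a random perfect matching whose edge at each vertex is nearly uniformly distributed (Lemma~\ref{lem:pm}). This plays the role that the spread distribution plays in~\cite{KKKOP}. Its proof uses the absorbing method of~\cite{RRS}, in the lattice form developed in~\cite{LM,KM,Han}. Removing such matchings one at a time preserves linkedness and gives an approximate decomposition.

To deal with the remaining edges we set aside regular subhypergraphs in advance. This strategy comes from the robust decomposition lemma of K\"uhn and Osthus~\cite{KO}, but our construction is different. Start from a perfect matching $B$, and let an arc $uv$ stand for the edge obtained by replacing $u$ by $v$ in its edge of $B$. (Auxiliary graphs between $(k-1)$-sets and vertices were also used for packings in~\cite{FK,FKS}.) We choose a regular digraph of such arcs. The leftover edges are covered by perfect matchings whose other edges are arcs, in such a way that the unused arcs still form a regular digraph. K\H onig's theorem then decomposes the unused arcs.

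One such \emph{absorber} has degree $\Theta(n)$, so we need $\Theta(n^{k-2})$ of them. We do not try to split the leftover into regular pieces. Instead each absorber receives a nearly regular piece and passes a remainder of degree $O(\log n)$ to the next one. The last absorber automatically receives a regular piece, and leaves nothing.

As in~\cite{RRS,TZ,KKKOP}, the proof of Theorem~\ref{thm:main} has a separate case in which $H$ is close to some $\cP(A,i)$. There we share out the edges of the wrong parity among the $D$ matchings and apply Theorem~\ref{thm:missing} with two parts.

\section{Tools}

\subsection{Concentration and linkedness}

We use the Chernoff and Azuma--Hoeffding inequalities. We also use the bounded differences inequality, both for independent choices and for uniformly random subsets of given size.

Among the $t$-walks from $u$ to $v$, an edge meeting $\{u,v\}$ is used by $O(n^{kt-k})$, and any other edge by $O(n^{kt-k-1})$. A vertex outside $\{u,v\}$ is used by $O(n^{kt-2})$ of them. These bounds and the bounded differences inequality give the following facts, which we use without further reference.

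\begin{proposition}
Let $1/n\ll\beta\ll\eta,1/t,1/k$ and $1/n\ll c$, and let $H$ be an $(\eta,t)$-linked $n$-vertex $k$-graph.
\begin{enumerate}[label=\upshape(\roman*)]
\item All degrees are at least $\eta n^{k-1}$, and all parts have size at least $\eta n$.
\item Deleting at most $\beta n$ vertices, and at most $\beta n^{k-1}$ edges at each remaining vertex, leaves an $(\eta/2,t)$-linked $k$-graph.
\item If each edge is kept independently with probability at least $c$, then with high probability the result is $(c^{2t}\eta/2,t)$-linked.
\item If $X$ is uniformly random subject to a given value $\bi(X)=\bi(V)/2+O(1)$, then with high probability $H[X]$ is $(\eta/2,t)$-linked.
\end{enumerate}
\end{proposition}

\subsection{Edge-colourings}

The next theorem is due to Pippenger and Spencer~\cite{PS}. This form of it is also a special case of Kahn's theorem~\cite{Kahn}.

\begin{theorem}\label{thm:PS}
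Let $1/\Delta,\zeta\ll\eps,1/k$. If a $k$-graph has maximum degree at most $\Delta$, and each pair of vertices lies in at most $\zeta\Delta$ edges, then its chromatic index is at most $(1+\eps)\Delta$.
\end{theorem}

By the Beck--Fiala theorem~\cite{BF}, any $k$-graph $G$ can be split into two $k$-graphs in which each vertex $v$ has degree $d_G(v)/2\pm k$.

\begin{corollary}\label{cor:BF}
Let $T=2^j$. Every $D$-regular $k$-graph has a partition $L_1,\dots,L_T$ such that, for each $i$, all degrees in $L_1\cup\dots\cup L_i$ are $iD/T\pm2kj$.
\end{corollary}

\begin{proof}
Halve $j$ times. By induction, each piece obtained after $h$ rounds has degrees $D/2^h\pm2k$. An initial segment is a union of at most $j$ such pieces.
\end{proof}

\subsection{Bipartite graphs}

\begin{lemma}\label{lem:bip}
Let $G$ be a bipartite graph with sides $X,Y$ of size $m$, in which any two vertices of $Y$ are joined by at least $\eta m^{2t-1}$ walks of length $2t$. Suppose that all degrees are $r\pm h$, where $r$ and $h$ are integers and $0\le h\le\eta^2m/(100t)$. Then $G$ has $r':=r-\lceil5t/\eta\rceil h$ edge-disjoint perfect matchings.
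\end{lemma}

\begin{proof}
By the integrality of flows and K\H onig's theorem, it suffices to find edge weights in $[0,1]$ with sum $r'$ at every vertex. Give weight $r'/d(x)$ to each edge at $x\in X$. As $r+h\ge\eta m$, these weights lie in $[1/2,\,1-4th/(\eta m)]$. The sum at $y\in Y$ is $r'+\eps_y$, where $|\eps_y|\le2h$ and $\sum_y\eps_y=0$.

For each ordered pair $(y,y')$ in $Y$, move the amount $\eps_y/m$ from $y$ to $y'$. To do so, divide it equally among the walks of length $2t$ from $y$ to $y'$, and alternately subtract and add along each walk. Afterwards all sums equal $r'$. Each edge is traversed at most $2tm^{2t-1}$ times in total, so its weight changes by at most $4th/(\eta m)\le1/2$.
\end{proof}

\subsection{Zero-sum groups}

Let $\Gamma$ be a finite subset of an abelian group. An \emph{atom} is a minimal nonempty multiset of elements of $\Gamma$ with sum zero. By Dickson's lemma there are only finitely many atoms. Every multiset with sum zero is a union of atoms.

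\begin{lemma}\label{lem:group}
For all $\Gamma$ and $k$ there is $C$ with the following property. Consider a family of items, each having a \emph{label} in $\Gamma$ and a nonempty \emph{support} of size at most $k$. Suppose that the labels sum to zero, no element lies in more than $\Delta$ supports, and each label in use is carried by at least $C\Delta$ items. Then the items can be partitioned into groups of size at most $C$, each having label sum zero and pairwise disjoint supports.
\end{lemma}

\begin{proof}
Let $C_0$ be the largest size of an atom, and let $C:=2kC_0+1$. Partition the items into zero-sum groups of size at most $C_0$, minimizing the number of intersecting pairs within groups. Suppose that $x$ meets another item of its group $g$. At most $kC_0\Delta$ items meet an item of $g$, and at most $kC_0\Delta$ items belong to a group in which some item meets $x$. So some item $x'$ with the same label as $x$ is of neither kind. Exchanging $x$ and $x'$ contradicts minimality.
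\end{proof}

\section{Random matchings and approximate decompositions}

\subsection{A nearly uniform perfect matching}

\begin{lemma}\label{lem:pm}
Let $1/n\ll\beta\ll\mu,\eta,1/t,1/k$. Let $H$ be a $(D,\beta)$-regular $(\eta,t)$-linked $k$-graph on an $n$-set $V$. Let $W\subseteq V$ have size at most $\beta n$ and admissible complement. Then there is a random perfect matching $M$ of $H-W$ such that
\begin{enumerate}[label=\upshape(\roman*)]
\item $\sum_{e\ni v}|\Prob[e\in M]-1/d_H(v)|\le\mu$ for every $v\in V\setminus W$;
\item for each $\omega\colon H\to[0,1]$, with high probability $\omega(M)=\omega(H)/D\pm\mu n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $\nu$ with $\beta\ll\nu\ll\mu,\eta,1/t,1/k$.

\step{Step 1: exceptional vertices.}
Let $Z$ be the set of vertices outside $W$ whose degree is not $D\pm\beta n^{k-1}$. Cover them in turn, each by a uniformly random edge avoiding $W$, the other vertices of $Z$, and the edges already chosen. Each time only $O(\beta)n^{k-1}$ edges are excluded, so (i) will hold for $v\in Z$. A given vertex outside $Z$ is covered with probability $O(\beta)$. Let $H_1$ be obtained by deleting $W$ and the covered vertices. It is $(\eta/2,t)$-linked, its degrees are $(1\pm O(\beta))D$, and $V(H_1)$ is admissible.

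\step{Step 2: absorbers.}
Let $Q=\{w_1,\dots,w_k\}\subseteq V(H_1)$ be such that $\bi(Q)$ is a type. A sequence of $kt$ disjoint edges of $H_1-Q$ \emph{absorbs} $Q$ if their vertices together with $Q$ span a perfect matching. To build one, choose an edge $\{y_1,\dots,y_k\}$ with $y_j$ in the part of $w_j$, and a $t$-walk from $w_j$ to $y_j$ for each $j$, all without accidental intersections. Then the edges $S_i+u_i$ of these walks absorb $Q$, since they can be exchanged for the edges $S_i+u_{i-1}$ and $\{y_1,\dots,y_k\}$. This gives $\Omega(n^{k^2t})$ absorbing sequences, which is a proportion $\Omega(1)$ of all sequences of $kt$ edges.

Sample $\lfloor\nu n\rfloor$ edges of $H_1$ independently and uniformly, and cut the sample into consecutive sequences of length $kt$. Let $A$ consist of the sampled edges meeting no other sampled edge. Let $U$ be the set of vertices of $H_1$ in no sampled edge. With high probability only $O(\nu^2)n$ sampled edges are outside $A$, and so:
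\begin{itemize}
\item every $Q$ as above is absorbed by $\Omega(\nu n)$ of our sequences that lie in $A$;
\item $A$ has $\Omega(\nu n)$ edges of each type.
\end{itemize}
Any $k-1$ given vertices of $H_1$ lie in $U$ with probability $(1\pm O(\beta))e^{-k(k-1)\nu}$. So with high probability all degrees in $H[U]$ are $(1\pm\sqrt\beta)D'$, where $D':=e^{-k(k-1)\nu}D$.

\step{Step 3: an almost perfect matching.}
Partition $U$ uniformly at random into $q:=\lceil\sqrt n\rceil$ blocks whose sizes differ by at most one. With high probability all degrees inside blocks are $(1\pm2\sqrt\beta)D'q^{1-k}$. By Theorem~\ref{thm:PS}, the edges inside each block can be partitioned into $m:=\lceil(1+3\sqrt\beta)D'q^{1-k}\rceil$ matchings. Choose one of these uniformly and independently for each block, and let $M'$ be their union. Each vertex of $U$ is covered with probability at least $1-6\sqrt\beta$. By Hoeffding's inequality, with high probability $M'$ covers all but $\nu^2n$ vertices of $U$.

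\step{Step 4: completion.}
The set $R$ of vertices of $H_1$ not covered by $A\cup M'$ is admissible and has size $O(\nu^2)n$. So $\bi(R)$ is an integer combination of types whose coefficients have absolute sum $O(\nu^2)n$. Cancel the negative coefficients by removing edges of these types from $A$ and adding their vertices to $R$. Now $R$ can be partitioned into $O(\nu^2)n$ sets $Q$ for which $\bi(Q)$ is a type. We absorb them using distinct sequences that are still contained in $A$. This gives a perfect matching $M\supseteq M'$ of $H-W$. We condition on the high probability events above, which changes probabilities only by superpolynomially small amounts.

An edge $e$ avoiding $W\cup Z$ lies in $U$ with probability $1-O(\nu)$. It then lies inside a block with probability $(1+o(1))q^{1-k}$, and is then chosen with probability $1/m$. Hence $\Prob[e\in M]\ge(1-O(\nu))/D$. For $v\notin W\cup Z$ this applies to all but $O(\beta)n^{k-1}$ edges at $v$. As the probabilities at $v$ sum to $1$, (i) follows.

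For (ii), note that $\omega(H[U])=\omega(H)\pm O(\nu)n^k$. With high probability each block spans weight $q^{-k}(\omega(H[U])\pm\beta n^k)$. Hoeffding's inequality over the blocks then gives $\omega(M')=\omega(H)/D\pm O(\nu)n$ with high probability. Finally, $|M\setminus M'|=O(\nu)n$.
\end{proof}

\subsection{Removing many matchings}

\begin{lemma}\label{lem:remove}
Let $1/n\ll\beta\ll\eta'\ll\delta,\eta,1/t,1/k$. Let $H$ be a $(D,\beta)$-regular $(\eta,t)$-linked $k$-graph on an $n$-set $V$. Let $W_1,\dots,W_m\subseteq V$ have size at most $\beta n$ and admissible complements, and suppose that
\[
d_H(v)-|\{c:v\notin W_c\}|\ge\delta n^{k-1}\quad\text{for all }v\in V.
\]
Then there are edge-disjoint matchings $M_1,\dots,M_m$ with $V(M_c)=V\setminus W_c$ whose removal leaves an $(\eta',t)$-linked $k$-graph. Moreover, given at most $n$ subsets of $H$ of size at least $\eta n^k$, we can ensure that each of them retains at least $\eta'n^k$ edges.
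\end{lemma}

\begin{proof}
Let $\beta\ll\mu\ll\eta'$. Note that $m\le n^{k-1}$, so at most $\sqrt\beta n$ vertices lie in more than $\sqrt\beta n^{k-1}$ of the sets. After $c$ matchings have been removed, the remainder is therefore $(D-c,2\sqrt\beta)$-regular, and its minimum degree is at least $\delta n^{k-1}$. As long as it is $(\eta',t)$-linked, we choose the next matching at random by Lemma~\ref{lem:pm}. Otherwise we stop.

Fix $u,v$ in the same part, and let $X_cn^{kt-1}$ be the number of $t$-walks from $u$ to $v$ after $c$ steps. A matching has at most two edges meeting $\{u,v\}$, so $0\le X_{c-1}-X_c=O(n^{1-k})$. A walk uses at most $2t$ edges. By Lemma~\ref{lem:pm}(i), the probability that an edge is removed in a given step is at most $1/(\delta n^{k-1})$ plus an error, and these errors sum to at most $\mu$ at each vertex. Hence
\[
\E[X_c\mid M_1,\dots,M_{c-1}]\ge(1-\kappa)X_{c-1}-O(\mu)n^{1-k},\qquad\text{where }\kappa:=\frac{2t}{\delta n^{k-1}}.
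\]
As $(1-\kappa)^{-m}\le e^{3t/\delta}$, the stopped sequence $(1-\kappa)^{-c}X_c+c\,\mu' n^{1-k}$ is a submartingale for some $\mu'=O(\mu e^{3t/\delta})$. Its increments are $O_\delta(n^{1-k})$. By Azuma's inequality, with high probability $X_c\ge e^{-3t/\delta}\eta/2>\eta'$ up to and including the stopping time.

The same argument applies when $X_cn^k$ counts the remaining edges of one type or of one of the given subsets. By a union bound, with high probability the process does not stop early and its outcome is as required.
\end{proof}

\section{Decompositions of linked hypergraphs}

The following lemma is proved in Section~\ref{sec:absorber}. Subject to it, we now prove Theorems~\ref{thm:linked} and~\ref{thm:missing}.

\begin{lemma}[Absorber lemma]\label{lem:absorber}
Let $1/n\ll\delta\ll\eta,1/t,1/k$. Let $H$ be a regular $(\eta,t)$-linked $k$-graph on an admissible $n$-set $V$. Then $H$ has a regular spanning subhypergraph $A$ of degree at most $n$ with the following property.

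Let $0\le K\le\sqrt n$ and $0\le\ell_0\le\delta n$ be integers. Let $L$ be a $k$-graph on $V$ which is edge-disjoint from $A$, whose types are types of $H$, and whose degrees are all $\ell_0\pm K$. Then $A\cup L$ can be partitioned into perfect matchings and a $k$-graph of maximum degree at most $K/\delta$.
\end{lemma}

\subsection{Proof of Theorem~\ref{thm:linked}}

Admissibility is clearly necessary. For the converse, let $1/n\ll\delta,\eps\ll\eta,1/t,1/k$, and let $T$ be a power of two with $\eps n^{k-2}/2<T\le\eps n^{k-2}$. Remove subhypergraphs $A_1,\dots,A_T$ given by Lemma~\ref{lem:absorber} one after another. This is possible because each vertex loses at most $\eps n^{k-1}$ edges, so the remainder stays regular and $(\eta/2,t)$-linked. By Lemma~\ref{lem:remove} with all $W_c=\varnothing$, we can then remove perfect matchings until what is left is a regular $k$-graph $L$ of degree $\lceil\delta\eps n^{k-1}/4\rceil$.

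Let $L_1,\dots,L_T$ be the partition of $L$ from Corollary~\ref{cor:BF}, and let $K:=\lceil4k\log_2T\rceil$. Put $R_0:=\varnothing$. For $i=1,\dots,T$ we partition $A_i\cup R_{i-1}\cup L_i$ into perfect matchings and a $k$-graph $R_i$ of maximum degree at most $K/\delta$.

Suppose that this has been done before step $i$. The $A_j$ and the perfect matchings are regular. So the degree sequences of $R_{i-1}\cup L_i$ and $L_1\cup\dots\cup L_i$ differ by a constant. In particular, the degrees of $R_{i-1}\cup L_i$ differ from each other by at most $K$. They are at most $\delta n/2+K+K/\delta+1\le\delta n$, so the property of $A_i$ yields $R_i$. At the last step $L_1\cup\dots\cup L_T=L$ is regular, and hence so is $R_{T-1}\cup L_T$. We may then use the property of $A_T$ with $K=0$, which gives $R_T=\varnothing$. \qed

\subsection{Proof of Theorem~\ref{thm:missing}}

Let $\beta\ll\eta'\ll\delta\ll\eta''\ll\gamma\ll\eta,1/t,1/k,1/w$. We call the indices $c\in[D]$ \emph{colours}. To \emph{give} an edge $e$ to a colour $c$ with $e\cap W_c=\varnothing$ means to delete $e$ from $H$ and add its vertices to $W_c$. This preserves the admissibility of $V\setminus W_c$, and it preserves the identity
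\begin{equation}\label{eq:deg}
d_H(v)=|\{c:v\notin W_c\}|\qquad\text{for all }v.
\end{equation}

\step{Step 1: making $V$ admissible.}
Let $Y$ be the original set $W_1$. For each $y\in Y$ in turn, consider the bipartite graph between the remaining edges $e$ at $y$ and the colours $c$ with $y\notin W_c$, in which $e$ and $c$ are adjacent if $e\cap W_c=\varnothing$. By~\eqref{eq:deg} its sides have the same size, which is at least $\eta n^{k-1}/2$. Each of its vertices has $O(\beta)n^{k-1}$ non-neighbours. So it has a perfect matching, and we give the edges at $y$ to the colours accordingly.

Now delete $Y$ from $V$ and from all the sets $W_c$. In the new instance $H$ is $(\eta/2,t)$-linked, $|W_c|\le(k+1)w$, and each vertex lies in at most $2\beta n^{k-1}$ sets. Moreover $V$ is admissible, and hence so is each $W_c$.

\step{Step 2: two halves.}
Since $\bi(V)\in\Lambda$, there is a vector $\mathbf x\in\Lambda$ at distance $O(1)$ from $\bi(V)/2$. Choose $X_1$ uniformly subject to $\bi(X_1)=\mathbf x$, and let $X_2:=V\setminus X_1$. Both sets are admissible. With high probability each $H[X_j]$ is $(\eta/4,t)$-linked with degrees $2^{1-k}D\pm O(\beta)n^{k-1}$. Also, with high probability every value of $\bi(e\cap X_1)$ that is attained by an edge $e$ is attained by $\Omega(n^k)$ edges.

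The number of colours with $W_c\subseteq X_j$ has mean $\Omega(D)$. Its variance is $O(\beta)D^2$, since only $O(\beta)D^2$ pairs of sets intersect. So we can fix $X_1$ as above, together with disjoint sets $\cC_0,\cC_1,\cC_2$ of $D_1:=\lceil\gamma n^{k-1}\rceil$ colours each, such that $W_c\subseteq X_1$ for $c\in\cC_0\cup\cC_1$ and $W_c\subseteq X_2$ for $c\in\cC_2$. Let $\cC:=\cC_0\cup\cC_1\cup\cC_2$. By sampling edges, choose linked spanning subhypergraphs $R_j\subseteq H[X_j]$ with degrees $3D_1-\delta n^{k-1}\pm O(\beta)n^{k-1}$. Their linkedness parameter is bounded below in terms of $\gamma$, $\eta$, and $t$.

\step{Step 3: the colours outside $\cC$.}
Apply Lemma~\ref{lem:remove} to $H\setminus(R_1\cup R_2)$ and the colours outside $\cC$. By~\eqref{eq:deg} the remainder $L$ has degrees $(\delta\pm O(\beta))n^{k-1}$, so the hypotheses hold. We may assume that every value of $\bi(e\cap X_1)$ attained on $L$ is attained at least $\eta'n^k$ times. We have
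\begin{equation}\label{eq:deg2}
d_{L\cup R_1\cup R_2}(v)=|\{c\in\cC:v\notin W_c\}|\qquad\text{for all }v.
\end{equation}

\step{Step 4: the edges of $L$.}
Label $e\in L$ by the image of $\bi(e\cap X_1)$ in $\Z^s/\Lambda$. Summing~\eqref{eq:deg2} over $X_1$ gives
\[
\sum_{e\in L}\bi(e\cap X_1)=\sum_{c\in\cC}\bi(X_1\setminus W_c)-\sum_{e\in R_1}\bi(e)\in\Lambda.
\]
By Lemma~\ref{lem:group}, $L$ splits into matchings of size $O(1)$, each covering an admissible subset of $X_1$ and hence also of $X_2$. Give these matchings greedily to the colours in $\cC_0$, allowing at most $\sqrt\delta n$ of them per colour. At any time only $O(\sqrt\delta)n^{k-1}<D_1$ colours are unavailable, because they are full or because $W_c$ meets the matching. Afterwards $|W_c|=O(\sqrt\delta)n$ and $X_j\setminus W_c$ is admissible for all $c\in\cC$ and $j\in\{1,2\}$. Also,~\eqref{eq:deg2} now holds with $L=\varnothing$.

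\step{Step 5: inside the halves.}
Apply Lemma~\ref{lem:remove} to $R_1$ and the sets $W_c\cap X_1$ with $c\in\cC_0\cup\cC_1$. Here $O(\sqrt\delta)$ plays the role of $\beta$. The sets $W_c$ with $c\in\cC_2$ avoid $X_1$, so by~\eqref{eq:deg2} the remainder is exactly $D_1$-regular. It is also $(\eta'',t)$-linked. By Theorem~\ref{thm:linked} it splits into $D_1$ perfect matchings of $X_1$, one for each colour of $\cC_2$. Treat $R_2$ in the same way, with $\cC_1$ and $\cC_2$ interchanged. Every edge now has a colour, and every colour covers exactly the required vertices. \qed

\section{Proof of Theorem~\ref{thm:main}}

Let $1/n\ll1/C\ll\eps\ll\beta\ll\eta'\ll\eta\ll1/k$, and let $H$ be a $k$-graph on $V$ as in the theorem. In this section implicit constants depend only on $k$.

\subsection{A dichotomy}

For families of $(k-1)$-subsets of $V$, let $\dist(\cF,\cF'):=|\cF\triangle\cF'|/\binom n{k-1}$, and let $\overline\cF$ denote the complement of $\cF$. Write $N(v)$ for $N_H(v)$. Call $u$ and $v$ \emph{opposite} if $\dist(N(u),\overline{N(v)})\le\eps$. Every link has density at least $1/2-o(1)$. So if $u$ and $v$ are not opposite, then $|N(u)\cap N(v)|\ge\frac\eps3\binom n{k-1}$.

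If every vertex is opposite to fewer than $n/3$ vertices, then $H$ is $(\Omega(\eps^2),2)$-linked with a single part, and Theorem~\ref{thm:linked} applies. So suppose that some vertex, with link $\cF$, is opposite to all vertices of a set $X$ of size at least $n/3$. Let $I$ be the set of vertices whose link has distance more than $5\eps$ from both $\cF$ and $\overline\cF$.

If $\dist(N(v),\cF)>2\eps$, then $v$ is opposite to no vertex of $X$. This includes all $v\in X\cup I$. Every other vertex is opposite to no vertex of $I$. Suppose that $|I|\ge\eps n$. Then any $v,v'$ are joined by at least $\eps^2n^3/3$ sequences $v,y,x,y',v'$ with $y,y'\in X\cup I$ and $x\in X$ in which consecutive vertices are not opposite. Hence $H$ is $(\Omega(\eps^6),4)$-linked, and again Theorem~\ref{thm:linked} applies. We may thus assume that $|I|<\eps n$.

Put $\sigma(v):=1$ if $\dist(N(v),\cF)\le5\eps$, and $\sigma(v):=-1$ otherwise. For $x\in V^k$ let $h(x):=1$ if $\{x_1,\dots,x_k\}\in H$, and $h(x):=-1$ otherwise. For uniformly random $x$, the product $h(x)\sigma(x_k)$ agrees with a fixed function of $x_1,\dots,x_{k-1}$ with probability at least $1-7\eps$. So resampling $x_k$ changes $g(x):=h(x)\prod_j\sigma(x_j)$ with probability at most $14\eps$. By symmetry the same is true for every coordinate. Resampling the coordinates one after another shows that $g$ takes a single value with probability at least $1-14k\eps$.

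This means that $|H\triangle\cP(A_0,i)|=O(\eps)n^k$ for $A_0:=\sigma^{-1}(-1)$ and some $i\in\{0,1\}$. Since $H$ is regular and has an opposite pair, its density is $1/2\pm\eps$. Therefore $|1-2|A_0|/n|^k=O(\eps)$.

\subsection{The parity case}

Let $Z$ be the set of vertices lying in more than $\sqrt\eps n^{k-1}$ sets of $H\triangle\cP(A_0,i)$. Then $|Z|=O(\sqrt\eps)n$. Choose $A$ with $A\triangle A_0\subseteq Z$ so as to minimize the size of $G:=H\setminus\cP(A,i)$. Let $\cP:=\cP(A,i)$ and $H_0:=H\cap\cP$.

Both $A$ and $V\setminus A$ have size at least $n/3$. Each vertex outside $Z$ lies in $O(\sqrt\eps)n^{k-1}$ sets of $H\triangle\cP$, so $|H\triangle\cP|=O(\sqrt\eps)n^k$. Moving a vertex of $Z$ to the other side changes the parity of all its edges, so $G$ has maximum degree at most $D/2$.

With parts $A$ and $V\setminus A$, the $k$-graph $H_0$ is $(D,\beta)$-regular and $(\eta,2)$-linked. Indeed, it has $\Omega(n^k)$ edges of every type $(j,k-j)$ with $j\equiv i\pmod2$. Moreover, if $u$ and $x\notin Z$ lie in the same part, then $|N_{H_0}(u)\cap N_{H_0}(x)|\ge D/2-O(\sqrt\eps)n^{k-1}$.

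As $k\ge3$, the lattice $\Lambda$ is generated by $(i,k-i)$ and $(2,-2)$. Let $p\in\{0,1\}$ satisfy $p\equiv|A|-in/k\pmod2$. Then for every matching $P\subseteq G$,
\begin{equation}\label{eq:parity}
V\setminus V(P)\text{ is admissible if and only if }|P|\equiv p\pmod2.
\end{equation}
Computing $\sum_{e\in H}|e\cap A|=D|A|$ modulo $2$ gives $|G|\equiv pD\pmod2$.

For $u\in A$ and $v\notin A$, no $(k-1)$-set avoiding $u$ and $v$ lies in both $N_\cP(u)$ and $N_\cP(v)$. So on one of the two sides all degrees in $\cP$ are at most $\frac12\binom{n-1}{k-1}+n^{k-2}$. Each vertex on that side has degree at least $(C-1)n^{k-2}$ in $G$. Hence $|G|\ge(C-1)n^{k-1}/(3k)$. By taking a random subset we find $G_1\subseteq G$ with exactly $2D$ edges and maximum degree at most $\beta D$.

Split $[D]$ into $\cC_1$ and $\cC_2$ with $|\cC_1|=\lceil0.6D\rceil$. We now partition $G$ into matchings $P_1,\dots,P_D$ with $|P_c|\equiv p\pmod2$.

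First put a different \emph{private} edge of $G_1$ into $P_c$ for each $c\in\cC_1$. If $p=1$, do the same for each $c\in\cC_2$. Next add the edges of $G\setminus G_1$ greedily to the matchings $P_c$ with $c\in\cC_1$, allowing at most $\beta n/k$ edges in each. At most $D/100$ matchings are ever full. We start with the edges having at least two vertices in $Z$. Each of these meets at most $k|Z|n^{k-2}+k\beta D$ edges placed before it. Each of the other edges meets at most $D/2+O(\sqrt\eps)n^{k-1}$ edges of $G$. So the greedy procedure succeeds.

Now remove the private edge from each $P_c$ whose size has the wrong parity. The unplaced edges all lie in $G_1$, there are at least $D$ of them, and their number is even because $|G|\equiv pD\pmod 2$. Each meets at most $k\beta D$ others. By Dirac's theorem they can be split into pairs of disjoint edges. There are at most $D$ pairs. Add them greedily to the matchings $P_c$ with $c\in\cC_2$, allowing at most ten pairs in each. At most $D/10+2k\beta D<|\cC_2|$ matchings are unavailable at any time, so this succeeds too.

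Let $W_c:=V(P_c)$. By~\eqref{eq:parity} each $V\setminus W_c$ is admissible, and $d_{H_0}(v)=|\{c:v\notin W_c\}|$ for all $v$. The sets $W_c$ with $c\in\cC_2$ have size at most $21k$, and each vertex lies in at most $\beta D$ of them. In particular, each vertex lies outside at least $D/3$ of them.

So Lemma~\ref{lem:remove} applies to $H_0$ and the sets $W_c$ with $c\in\cC_1$, and it leaves an $(\eta',2)$-linked remainder. Theorem~\ref{thm:missing} applies to this remainder and the sets $W_c$ with $c\in\cC_2$. Together they partition $H_0$ into matchings $M_c$ with $V(M_c)=V\setminus W_c$. The sets $M_c\cup P_c$ form a $1$-factorization of $H$. \qed

\section{Proof of Lemma~\ref{lem:absorber}}\label{sec:absorber}

We first remove small codegrees, then construct the digraph described in the outline, and finally show that it absorbs.

\subsection{Removing small codegrees}

\begin{lemma}\label{lem:clean}
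Let $1/n\ll\theta\ll\eta'\ll\eta,1/t,1/k$, and let $H$ be a regular $(\eta,t)$-linked $n$-vertex $k$-graph. Then $H$ has a spanning $(\eta',t)$-linked subhypergraph $H'$, with all degrees $D'\pm o(n^{k-1})$ for some $D'$, such that
\[
d_a(S):=|\{v\in V_a:S+v\in H'\}|
\]
is either $0$ or at least $\theta n$ for every $(k-1)$-set $S$ and every part $V_a$.
\end{lemma}

\begin{proof}
Let $\zeta:=\sqrt\theta$. Whenever some $S$ has at least one but fewer than $\zeta n$ extensions $S+v$ with $v$ in some part $V_a$, delete all these edges. Let $H_1$ be the final $k$-graph. Only $O(\zeta)n^k$ edges are deleted.

We claim that $H_1$ is $(\eta/2,t)$-linked. Consider the $t$-walks from $u$ to $v$. Only $O(\zeta)n^{kt-1}$ of them use a deleted edge $S_i+u_j$ with $0<j<t$. If the first edge $S_1+u$ is deleted on account of $S_1$, then $S_1+u_1\notin H_1$, so the walk has been counted already. Otherwise that edge is deleted on account of a set containing $u$, and there are only $O(\zeta)n^{k-1}$ such edges. The last edge is treated in the same way, and the claim follows.

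We restore regularity by weighting. For a deleted edge $f=\{w_1,\dots,w_k\}$, choose a uniformly random edge $f'=\{y_1,\dots,y_k\}\in H_1$ of the same type, with $y_j$ in the part of $w_j$. For each $j$ choose a uniformly random $t$-walk in $H_1$ from $w_j$ to $y_j$. The indicator vectors satisfy
\[
\one_f=\one_{f'}+\sum_{\text{the $k$ walks}}\ \sum_{i=1}^t\bigl(\one_{S_i+u_{i-1}}-\one_{S_i+u_i}\bigr).
\]
For $e\in H_1$, let $x_e$ be $1$ plus the sum over $f$ of the expected coefficient of $\one_e$ on the right. Then $\sum_{e\ni v}x_e=d_H(v)$ for every $v$.

A given edge $e$ occurs as $f'$, or as $S_i+u_j$ with $j\ge1$, with probability $O(n^{-k})$. Such terms contribute $O(\zeta)$ in total, and they include all the negative ones. The edge $e$ occurs as $S_1+u_0$ with probability $O(n^{1-k})$, and only if $f$ meets $e$. Such terms contribute $O(1)$. Hence $1/2\le x_e\le C_0$ for some $C_0=O(1)$. Let $H'$ contain each $e\in H_1$ independently with probability $x_e/C_0$. With high probability $H'$ is as required.
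\end{proof}

\subsection{The digraph}

Let $B$ be a perfect matching of $H$, whose edges we call \emph{bases}. For a vertex $u$, let $b(u)$ be the base containing $u$, and let $S(u):=b(u)\setminus\{u\}$. Let $\pi\colon V\to\Z_k$ be bijective on each base, and let $g\colon B\to\Z_k$. The \emph{cells} are the sets $\{v\in V_a:\pi(v)=j\}$. The \emph{profile} of a set is the vector of its intersection sizes with the cells. A profile is \emph{allowed} if summing it over the cells of each part gives a type of $H$. For an integer $z$ let
\[
T_z:=\{v\in V:\pi(v)\equiv g(b(v))+z \pmod k\}.
\]
Each $T_z$ contains one vertex of every base.

\begin{lemma}\label{lem:digraph}
Let $1/n\ll\rho\ll\eta,1/t,1/k$, and let $H$ be a regular $(\eta,t)$-linked $k$-graph on an admissible $n$-set $V$. There are $B,\pi,g$ as above, an integer $r$ with $\rho n\le r\le n/(2k)$, and a digraph $\vec A$ on $V$ such that the following hold.
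\begin{enumerate}[label=\upshape(A\arabic*)]
\item\label{A1} All in- and outdegrees equal $r$. Each arc $uv$ joins distinct vertices of one cell and satisfies $S(u)+v\in H$.
\item\label{A2} Each vertex has $r/k\pm n^{2/3}$ inneighbours and $r/k\pm n^{2/3}$ outneighbours in each $T_z$.
\item\label{A3} For all $z$ and all $v,v'$ in one cell, there are at least $\rho n^{2t-1}$ sequences $v=v_0,u_1,v_1,\dots,u_t,v_t=v'$ with $u_iv_{i-1},u_iv_i\in\vec A$ for all $i$ and with all inner terms in $T_z$.
\item\label{A4} Every allowed profile is the profile of at least $\rho n^k$ edges of $H$. Every profile that occurs in $B$ occurs there at least $\rho n$ times.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $1/n\ll\mu\ll\rho\ll\rho'\ll\theta\ll\eta'\ll\eta,1/t,1/k$, and take $H'$ from Lemma~\ref{lem:clean}. Write $N'(v)$ for links in $H'$. For $v,v'\in V_a$ and $e\in H'$ define
\[
\omega_v(e):=\sum_{\substack{u\in e\cap V_a\\ e\setminus\{u\}\in N'(v)}}\frac{\theta n}{d_a(e\setminus\{u\})},\qquad
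\omega_{v,v'}(e):=|\{u\in e\cap V_a:e\setminus\{u\}\in N'(v)\cap N'(v')\}|.
\]
These functions take values in $[0,k]$. Summing first over $S=e\setminus\{u\}$ gives $\omega_v(H')=\theta n\,d_{H'}(v)$ and $\omega_{v,v'}(H')\ge\theta n|N'(v)\cap N'(v')|$. By Lemma~\ref{lem:pm}(ii), $H'$ has a perfect matching $B$ with at least $\eta'n/2$ edges of each type such that, for all such $v,v'$,
\begin{equation}\label{eq:base}
\omega_v(B)=\theta n\pm\mu n\qquad\text{and}\qquad\omega_{v,v'}(B)\ge\theta n^{2-k}|N'(v)\cap N'(v')|-\mu n.
\end{equation}

Choose $\pi$ uniformly and independently on each base. Then~\ref{A4} holds with high probability. For distinct $u,v$ in one cell of $V_a$ with $S(u)+v\in H'$, insert the arc $uv$ independently with probability $\theta n/d_a(S(u))\in[\theta,1]$. By~\eqref{eq:base} and concentration, with high probability all in- and outdegrees are $\theta n/k\pm\mu n$. Likewise, any $v,v'$ in one cell have at least
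\[
\theta^3k^{-1}n^{2-k}|N'(v)\cap N'(v')|-\mu n
\]
common inneighbours. Moreover, with high probability any two vertices of a cell are joined by at least $k^{1-t}\eta'n^{kt-1}/2$ $t$-walks of $H'$ whose vertices $u_j$ all lie in that cell. Consequently they are joined by at least $\rho'n^{2t-1}$ sequences as in~\ref{A3}, if we ignore the condition involving $T_z$.

View the arcs in a cell as a bipartite graph between tails and heads. By Lemma~\ref{lem:bip}, we can delete at most $\sqrt\mu n$ arcs at each vertex to obtain a digraph $\vec A$ satisfying~\ref{A1}, with the same $r$ in all cells. At least half of the $\rho'n^{2t-1}$ sequences survive. Finally choose the values $g(b)$ uniformly and independently. Then~\ref{A2} and~\ref{A3} hold with high probability.
\end{proof}

\subsection{Absorbing the leftover}

\begin{proof}[Proof of Lemma~\ref{lem:absorber}]
Let $\delta\ll\lambda\ll\gamma\ll\rho\ll\eta,1/t,1/k$, and apply Lemma~\ref{lem:digraph}. In this proof implicit constants may also depend on $\rho$. Call a $k$-set \emph{degenerate} if it has at least two vertices in one base. We identify an arc $uv$ with the degenerate edge $S(u)+v$. Since $k\ge3$ and $v\notin b(u)$, distinct arcs give distinct edges. These edges form a $kr$-regular $k$-graph.

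Each vertex lies in only $O(n^{k-2})$ degenerate sets. By~\ref{A4} and repeated use of Lemma~\ref{lem:pm}, $H$ has $\ell_1:=\lceil\lambda n\rceil$ edge-disjoint perfect matchings without degenerate edges, each containing at least $\rho n/2$ edges of every allowed profile. Let $F$ be their union, and let $A:=\vec A\cup F$. Then $A$ is regular of degree $kr+\ell_1\le n$.

Now let $L$, $\ell_0$, and $K$ be as in the lemma, and put $\ell:=\ell_0+\ell_1$. All degrees in $F\cup L$ are $\ell\pm K$. Below, every quantity written as $O(K)$ is zero when $K=0$.

\step{Step 1: balanced groups.}
Create $\ell$ \emph{tokens} for each base. The \emph{items} are the tokens and the edges of $F\cup L$. The label of an edge is its profile, and its support is the set of bases it meets. The label of a token of $b$ is minus the profile of $b$, and its support is $\{b\}$. Each base lies in $O(\lambda n)$ supports.

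To each degenerate edge $f\in L$, \emph{attach} one token of every base containing at least two vertices of $f$. We can use distinct tokens, and at most $\ell_1/2$ of each base. An item is \emph{free} if it is a non-degenerate edge or an unattached token. By~\ref{A4} and the choice of $F$, each label in use is carried by at least $\rho\lambda n^2/2$ free items.

The sum $\mathbf s$ of all labels satisfies $\|\mathbf s\|_1\le Kn$. Add at most $Kn$ signed unit vectors to make the sum zero, and split the resulting multiset into atoms. The atoms containing an added vector provide a multiset of $O(Kn)$ original labels with sum $\mathbf s$. We \emph{discard} free items with exactly these labels, so that each base lies in the supports of only $O(K)$ discarded items. This can be done greedily. Indeed, if $K\ge1$, then for a large constant $C_1$ only $O(n/C_1)$ bases ever reach $C_1K$ discards, and they block only $O(\lambda n^2/C_1)$ items.

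The remaining labels sum to zero, so each of them lies in an atom made of labels in use. For each degenerate edge $f$, form a group as follows. Start with $f$ and its attached tokens. Complete the label of each of these to an atom by adding unused free items, whose supports are disjoint from each other and from that of $f$. This uses only $O(\delta n^2)$ items in total, so it can be done greedily. Partition all other undiscarded items into groups by Lemma~\ref{lem:group}. Every group has size $O(1)$ and label sum zero.

\step{Step 2: rows.}
Let $m_0:=\lceil\gamma n\rceil$ and $m:=km_0+\ell$. There are $O(\lambda n^2)$ groups, and the support of each meets those of $O(\lambda n)$ others. So we can distribute the groups greedily into \emph{rows} $1,\dots,m$, such that each row has at most $\gamma^2n$ groups and these have disjoint supports. Let $P_z$ be the set of edges in row $z$, and let $Q_z$ be the set of bases having a token in row $z$. Then $P_z$ is a matching, each base outside $Q_z$ contains at most one vertex of $V(P_z)$, and
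\begin{equation}\label{eq:balance}
|V(P_z)\cap X|=|V(Q_z)\cap X|\qquad\text{for every cell }X.
\end{equation}
Each base lies in $\ell-O(K)$ of the sets $Q_z$. Each vertex is covered by $\ell\pm O(K)$ of the matchings $P_z$.

For each row $z$, we choose a set $U_z$ consisting of one vertex from each base outside $Q_z$. We require that
\begin{enumerate}[label=\upshape(U\arabic*)]
\item\label{U1} $V(P_z)\subseteq U_z\cup V(Q_z)$ and $|U_z\triangle T_z|\le\gamma n$ for every $z$;
\item\label{U2} every vertex lies in $m_0+O(K)$ of the sets $U_z$.
\end{enumerate}
To begin with, for each base $b\notin Q_z$ take its vertex in $V(P_z)$ if there is one, and its vertex in $T_z$ otherwise. In the latter case call the choice \emph{flexible}. Each vertex is now chosen $m_0\pm O(\lambda n)$ times, and at least $m_0/2$ of these choices are flexible. The total number of choices at a base is $km_0+O(K)$.

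So we obtain~\ref{U2} by changing $O(\lambda n)$ flexible choices at each base. We make these changes greedily, with at most $\gamma^2n$ of them in any row. This is possible since only $O(\lambda n/\gamma^2)<m_0/4$ rows ever reach that limit. Then~\ref{U1} holds as well.

\step{Step 3: extending the rows.}
Process the rows in order. For row $z$ and a cell $X$, consider the bipartite graph of unused arcs with tails in $U_z\cap X$ and heads in
\[
\bigl((U_z\cup V(Q_z))\setminus V(P_z)\bigr)\cap X.
\]
By~\eqref{eq:balance} and~\ref{U1}, the two sides have the same size, and each differs from $T_z\cap X$ in $O(\gamma n)$ vertices. Earlier rows have used $O(\gamma n)$ arcs at each vertex. By~\ref{A2} all degrees are therefore $r/k\pm O(\gamma n)$. By~\ref{A3}, any two heads are joined by at least $\rho n^{2t-1}/2$ walks of length $2t$. So Lemma~\ref{lem:bip} gives a perfect matching of this bipartite graph.

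The chosen arcs from all cells, together with $P_z$, form a perfect matching of $V$. Indeed, the sets $S(u)$ with $u\in U_z$ partition $V\setminus(U_z\cup V(Q_z))$. Every other vertex either is covered by $P_z$ or is the head of exactly one chosen arc, and not both.

\step{Step 4: the remaining arcs.}
By~\ref{U2}, each vertex $v$ is the tail of $m_0+O(K)$ used arcs. The number of used arcs with head $v$ is
\[
|\{z:v\in U_z\}|+|\{z:b(v)\in Q_z\}|-|\{z:v\in V(P_z)\}|=m_0\pm O(K).
\]
So in each cell the unused arcs form a bipartite graph with degrees $r-m_0\pm O(K)$. By~\ref{A3}, any two heads are still joined by at least $\rho n^{2t-1}/2$ walks of length $2t$. Lemma~\ref{lem:bip} gives $r'$ edge-disjoint perfect matchings of each of these graphs, for a common value $r'=r-m_0-O(K)$.

Fix $j\in\Z_k$, and take one such matching from each cell inside $\pi^{-1}(j)$. The corresponding edges form a perfect matching of $V$, because the sets $S(u)$ with $\pi(u)=j$ partition $V\setminus\pi^{-1}(j)$. In this way we obtain $kr'$ further perfect matchings.

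What is left of $A\cup L$ consists of the edges discarded in Step~1 and $O(K)$ arcs at each vertex. Its maximum degree is $O(K)\le K/\delta$, as required.
\end{proof}

\end{document}
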